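\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hyp}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\slin}{\mathfrak{sl}}
\newcommand{\symp}{\mathfrak{sp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\To}{\longrightarrow}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
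\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\title{Lambda lengths and proper mapping class group actions on dense representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed oriented surface of genus at least $2$, and let $G$ be any connected noncompact simple Lie group with trivial centre, other than $PSL_2\R$ and $PSL_2\C$. We show that the mapping class group of $S$ acts properly discontinuously on a nonempty open set of conjugacy classes of representations $\pi_1 S \to G$ with dense image. These representations have proper energy on Teichm\"uller space.

In 4-dimensional hyperbolic space, we estimate the length of every simple closed curve by a product of the quaternionic lambda lengths of Mathews and Varsha. We also show that the 4-dimensional analogue of Bowditch's conjecture on punctured torus groups is false.
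\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview and main results}

In \cite{MV}, Mathews and Varsha identified spin-decorated horospheres in hyperbolic 4-space $\hyp^4$ with certain pairs of quaternions, called spinors. They showed that a bilinear form on spinors computes the lambda length between two horospheres, extending work of Penner \cite{Penner} and Mathews \cite{Mathews} in dimensions 2 and 3. In this paper we study a problem in dynamics, using their spinors for explicit computations in $\hyp^4$.

Let $S$ be a closed oriented surface of genus $g \geq 2$, and let $G$ be a connected noncompact simple Lie group with trivial centre. The mapping class group $\Mod(S)$ acts on $\Hom(\pi_1 S, G)/G$. The action is properly discontinuous on the open set of Anosov representations \cite{Labourie, GuichardWienhard}. These are discrete, and in real rank one they are the faithful convex cocompact representations. A basic problem, discussed for instance in \cite{Goldman06, Canary, TW}, is whether proper dynamics requires discreteness:
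\begin{quote}
\emph{For which $G$ can a domain of discontinuity for $\Mod(S)$ contain non-discrete representations?}
\end{quote}

For $PSL_2\R$ and $PSL_2\C$, conjectures going back to Goldman and Bowditch predict that it cannot \cite{Goldman06, Bowditch, Canary}. Non-discrete examples are well known in the parallel problems for free groups \cite{Minsky} and for surfaces with boundary \cite{TWZ}; see \cite{CMS} for a recent survey. For closed orientable surfaces, the strongest result we know is due to Tholozan and Wang \cite{TW}, who constructed such domains for $SL_d\C$ with $d \geq 4$. We know of no earlier example in a group of real rank one, or in $SL_3\R$ or $Sp_4\R$.

Our first main result answers the question, in every genus, for every simple group except the two classical ones. Fix a hyperbolic metric on $S$, and write $|\gamma|$ for the length of the closed geodesic homotopic to $\gamma$. For $A \in G$, write $\ell(A) = \inf_x d(x, Ax)$ for its translation length in the symmetric space of $G$.

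\begin{theorem}[Proper actions on dense representations]
\label{Thm:main}
Suppose $G$ is not isomorphic to $PSL_2\R$ or $PSL_2\C$. Then there are a nonempty open set $\U \subset \Hom(\pi_1 S, G)$ and a constant $c>0$ such that every $\rho \in \U$ has dense image and satisfies
\begin{equation}
\label{Eqn:displace}
\ell(\rho(\gamma)) \geq c\, |\gamma| \quad \text{for every simple closed curve } \gamma.
\end{equation}
The $\Mod(S)$-translates of the image of $\U$ form an open subset of $\Hom(\pi_1 S,G)/G$ on which $\Mod(S)$ acts properly discontinuously.
\end{theorem}

So for these groups the Anosov representations never form a maximal domain of discontinuity, and the action on dense representations is never ergodic. We prove nothing about $PSL_2\R$ or $PSL_2\C$.

For a point $J$ of Teichm\"uller space, let $E_\rho(J)$ be the infimum of the energies of $\rho$-equivariant maps from the universal cover of $(S,J)$ to the symmetric space. Goldman and Wentworth \cite{GoldmanWentworth} showed that $E_\rho$ is proper when $\rho$ is convex cocompact, and proved the converse for discrete faithful representations into $SL_2\C$. Our second result shows that, for the groups above, properness does not even imply discreteness.

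\begin{theorem}[Proper energy]
\label{Thm:energy}
Let $\U$ be as in Theorem~\ref{Thm:main}, and let $J_0$ be a point of Teichm\"uller space. There is $c'>0$ such that
\[
E_\rho(J) \geq c' e^{2 d_T(J_0,J)}
\]
for all $\rho \in \U$ and all $J$, where $d_T$ is the Teichm\"uller distance. In particular $E_\rho$ is proper.
\end{theorem}

\subsection{Lengths in hyperbolic 4-space}

We illustrate the proof in the case of $\hyp^4$. Following \cite{MV}, we write its orientation-preserving isometry group as $PSL_2\$$.

A parabolic element of $SL_2\C$ multiplies the spinor at its fixed point by $\pm 1$. Three parabolics of $PSL_2\C$ with product $1$ and no common fixed point are rigid: they generate the group of the thrice-punctured sphere. In $SL_2\$$, a parabolic can instead multiply its spinor by the quaternion $k$. We find three such parabolics, with product $1$, which generate a \emph{dense} subgroup.

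We regard this triple as a pair of pants with a horosphere at each cusp. Every arc joining cusps then has a quaternionic lambda length. Only six of these arcs are simple, and their lambda lengths are nonzero. We open the cusps into geodesics of length $2\eps$ and glue $2g-2$ copies of the result. A simple closed curve runs only along the six simple arcs, so its length is controlled by their lambda lengths.

\begin{theorem}[Lengths from lambda lengths]
\label{Thm:lengths}
There are a pants decomposition of $S$ and representations $\rho_\eps \colon \pi_1 S \To PSL_2\$$ with dense image, defined for small $\eps>0$, with the following property. Suppose a simple closed geodesic $\gamma$ crosses the cuffs $N \geq 1$ times, with twisting numbers $t_1, \ldots, t_N$, and its arcs in the pants have lambda lengths $\lambda_1, \ldots, \lambda_N$. Then
\[
\ell(\rho_\eps(\gamma)) = 2 \sum_{r=1}^N \log \frac{|\lambda_r| \cosh (t_r \eps)}{\eps} + N \cdot o(1),
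\]
where $o(1) \to 0$ as $\eps \to 0$, uniformly in $\gamma$.
\end{theorem}

The numbers $t_r$ and $\lambda_r$ are defined in Section~\ref{Sec:gluing}.

\subsection{The punctured torus}

Bowditch \cite[Conjecture A]{Bowditch} considered representations of the once-punctured torus group into $SL_2\C$ with parabolic commutator of trace $-2$. He conjectured that such a representation is quasifuchsian provided all non-peripheral simple closed curves are loxodromic, and only finitely many have trace of modulus at most $2$. One dimension higher, even linear growth of lengths is not enough.

\begin{theorem}[Bowditch's conditions in dimension 4]
\label{Thm:torus}
There is a non-discrete representation of the once-punctured torus group into $PSL_2\$$ such that the commutator is a parabolic translation, and the translation length of each non-peripheral simple closed curve is at least a fixed positive multiple of its cyclically reduced word length.
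\end{theorem}

\subsection{Structure and approach of this paper}

In Section~\ref{Sec:seeds} we recall spinors and construct the parabolic triple in $\hyp^4$. We isolate the properties we need in the notions of a \emph{seed} and a \emph{spinor module}. In Section~\ref{Sec:plumbing} we build closed surfaces from seeds and prove Theorem~\ref{Thm:lengths}. In Section~\ref{Sec:groups} we find seeds in three further groups, and show that these four suffice. Section~\ref{Sec:dynamics} proves Theorems~\ref{Thm:main} and~\ref{Thm:energy}. Section~\ref{Sec:torus} proves Theorem~\ref{Thm:torus} by an independent, elementary argument.

Several ingredients come from earlier work.
\begin{itemize}
\item The idea of obtaining proper dynamics by controlling only simple or primitive curves is due to Bowditch \cite{Bowditch} and Minsky \cite{Minsky}, and is also the basis of \cite{TW}.
\item Our gluing is a form of plumbing. For $SL_2\C$, Maloni and Series \cite{MaloniSeries} computed the leading terms of traces of simple curves in Kra's plumbing construction.
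\item Estimates for products of nearly rank one matrices are classical; see \cite{Benoist}.
\item Unipotent triples in $SU(2,1)$, including those we use, were studied by Parker and Will \cite{ParkerWill}.
\item The passage from \eqref{Eqn:displace} to proper dynamics and proper energy is standard; compare \cite{GoldmanWentworth, Labourie}.
\end{itemize}

\subsection{Remarks on notation and terminology}

We reserve $i,j,k$ for quaternions, with $\C = \R + \R i$. The indices $l,n$ range over $\{1,2,3\}$ when they label the elements of a seed. Closed curves are always homotopically nontrivial. We write $\rad(A)$ for the spectral radius of a real-linear map $A$, and
\[
T = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad
J_R = \begin{pmatrix} 0 & R \\ -R^{-1} & 0 \end{pmatrix} \quad (R>0).
\]

\section{Geometry of spinors and seeds}
\label{Sec:seeds}

\subsection{Quaternionic spinors}
\label{Sec:spinors}

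We recall what we need from \cite{MV}. Write $(a+bi+cj+dk)^* = a+bi+cj-dk$. The \emph{paravectors} are the elements of $\$\R^3 = \R + \R i + \R j$, and $\partial \hyp^4 = \$\R^3 \cup \{\infty\}$. A \emph{spinor} is a nonzero column $\kappa = (\xi,\eta) \in \HH^2$ with $\xi \overline{\eta} \in \$\R^3$. The \emph{bracket} on $\HH^2$ is
\[
\{\kappa_1, \kappa_2\} = \xi_1^* \eta_2 - \eta_1^* \xi_2.
\]

The group $SL_2\$$ consists of the matrices whose two columns are spinors with bracket $1$. It contains $SL_2\C$, the matrices $\diag(x, x^{*-1})$ for $x \in \HH^\times$, and the unitriangular matrices with a paravector off the diagonal. It acts on $\partial\hyp^4$ by $v \mapsto (av+b)(cv+d)^{-1}$, and $PSL_2\$ \cong SO^0(4,1)$. We use three results of \cite{MV}.
\begin{enumerate}
\item
The group $SL_2\$$ preserves the set of spinors and the bracket.
\item
A spinor corresponds equivariantly to a spin-decorated horosphere centred at $\xi\eta^{-1}$, and the bracket of two spinors is their lambda length. It vanishes exactly when the centres coincide.
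\item
A matrix $A \in SL_2\$$ is conjugate to $T$ if and only if $A \neq 1$ and $(A-1)^2=0$. It is then called a \emph{parabolic translation}, as is the isometry it defines.
\end{enumerate}

A loxodromic element is conjugate to some $\diag(x,x^{*-1})$, and the powers of any other element grow subexponentially. So for the action on $\HH^2$ we have
\begin{equation}
\label{Eqn:length_rad}
\ell(A) = 2 \log \rad(A).
\end{equation}

\subsection{Seeds and spinor modules}

Let $L$ be a connected semisimple linear Lie group.

\begin{defn}
A \emph{seed} in $L$ consists of three nontrivial homomorphisms $\iota_l \colon PSL_2\R \To L$ and three elements $m_l \in L$ such that
\begin{enumerate}
\item
$m_l^2=1$, and $m_l$ centralises the image of $\iota_l$;
\item
the elements $A_l = m_l \, \iota_l(T)$ satisfy $A_1A_2A_3=1$ and generate a dense subgroup of $L$.
\end{enumerate}
\end{defn}

\begin{defn}
\label{Def:module}
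Let $\F$ be $\R$ or $\HH$. A \emph{spinor module} for a seed is a right vector space $V \cong \F^d$ on which $L$ acts $\F$-linearly, possibly only up to sign. It is equipped with a map $\{\cdot,\cdot\} \colon V \times V \To \F$ which is $\F$-linear in the second variable, nonzero vectors $\kappa_1,\kappa_2,\kappa_3$, and a number $w>0$. We require that $m_l \kappa_l \in \kappa_l \F$, and that
\begin{equation}
\label{Eqn:limit}
\lim_{R \to \infty} R^{-w} \iota_l(J_R) = \pm \Pi_l, \quad \text{where} \quad \Pi_l v = \kappa_l \{\kappa_l, v\}.
\end{equation}
The \emph{simple lambda lengths} are
\[
\{\kappa_l,\kappa_n\} \quad \text{and} \quad \{\kappa_l, A_n^{\pm 1}\kappa_l\}, \qquad l \neq n.
\]
The module is \emph{nondegenerate} if none of them is zero.
\end{defn}

We give $V$ its standard Euclidean norm. As $m_l^2$ acts by $\pm 1$, the map $m_l$ is an isometry on the line $\kappa_l\F$.

To verify density we use the following fact, which goes back to Kuranishi \cite{Kuranishi}; see \cite[Theorem 2.1]{BG}.

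\begin{lem}
\label{Lem:dense}
There is a neighbourhood of $1$ in $L$ in which any elements whose logarithms generate the Lie algebra also generate a dense subgroup. Consequently, generating a dense subgroup is an open condition on finite tuples in $L$. \qed
\end{lem}

\subsection{A seed in dimension 4}

The scalar matrix $k$ lies in $SL_2\$$ and commutes with $SL_2\R$. It acts on $\$\R^3$ as the half turn about the real axis.

\begin{lem}
\label{Lem:screw}
If $M \in SL_2\$$ and $-M^2$ is a parabolic translation, then $M$ is conjugate to $\pm kT$.
\end{lem}

\begin{proof}
After conjugating, assume $-M^2=T^2$. Then $M$ fixes $\infty$, so it is upper triangular, and its top left entry $x$ satisfies $x^2=-1$. Hence $M$ acts as $v \mapsto Qv+b$, where $Q$ is a half turn. From $Qb+b=2$ we see that the axis of $Q$ is $\R$, and that $b-1$ is perpendicular to $\R$. Moving the origin to $(b-1)/2$ turns the map into $v \mapsto Qv+1$, which is the action of $kT$.
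\end{proof}

\begin{prop}
\label{Prop:seed4}
There is a seed in $PSL_2\$$ in which each pair $(\iota_l,m_l)$ is conjugate to the pair formed by the inclusion of $PSL_2\R$ and $\pm k$. For this seed, $\HH^2$ with its bracket is a nondegenerate spinor module with $w=1$.
\end{prop}

\begin{proof}
Let $\delta = 4/9$ and $\beta = 2/9$, so that $2\delta^2+\beta^2=2\beta$. Define paravectors
\[
p = \delta(1+i)+\beta j, \qquad q = \delta(1-i)+\beta j,
\]
and matrices
\[
A_1 = k\begin{pmatrix} 1 & p \\ 0 & 1\end{pmatrix}, \qquad
A_2 = \begin{pmatrix} 1 & 0 \\ q & 1\end{pmatrix} \begin{pmatrix} j & 0 \\ 0 & -j\end{pmatrix}, \qquad
A_3 = (A_1A_2)^{-1}.
\]

First we check that Lemma~\ref{Lem:screw} applies to each $A_l$. We have
\begin{equation}
\label{Eqn:squares}
-A_1^2 = \begin{pmatrix} 1 & 2\delta \\ 0 & 1\end{pmatrix}, \qquad
-A_2^2 = \begin{pmatrix} 1 & 0 \\ -2\delta i & 1\end{pmatrix}.
\end{equation}
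Conjugating $A_1A_2$ by $\diag(j,-j)$ gives
\[
M = \begin{pmatrix} i(1+pq) & ip \\ -iq & -i \end{pmatrix}.
\]
Direct multiplication shows that
\begin{gather*}
|p|^2=|q|^2=2\beta, \qquad p+ipi=q+iqi=2\beta j, \qquad ipiq=iqip=-2\beta, \\
pq = 2\delta^2-\beta^2+2\delta\beta(j+k).
\end{gather*}
In particular $i(1+pq)i = -(1+\overline{q}\,\overline{p})$ and $|1+pq|^2=1+4\beta$. These identities give
\[
M^2+1 = 2\beta \begin{pmatrix} -1 & -z \\ \overline{z} & 1\end{pmatrix},
\quad \text{where} \quad z = j+\overline{q} = \frac{4+4i+7j}{9}.
\]
Since $|z|=1$, this nonzero matrix has square zero. So $-M^2$ is a parabolic translation, and hence so is $-A_3^2$. We can therefore write $A_l = \pm h_l (kT) h_l^{-1}$ with $h_l \in SL_2\$$. Define $\iota_l$ and $m_l$ by conjugating the inclusion and $\pm k$ by $h_l$.

Second, we prove density. By the Shimizu--Leutbecher lemma, upper and lower unitriangular complex matrices with off-diagonal entries $b,c$ generate a non-discrete group whenever $0<|bc|<1$. This applies to \eqref{Eqn:squares}, as $4\delta^2=64/81$. So the closure of the group generated by those two matrices has a nonzero Lie algebra. This algebra is normalised by the logarithms of the two unipotents, which generate $\slin_2\C$ over $\R$. It is therefore all of $\slin_2\C$.

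Now $\slin_2\C = \so(3,1)$ is a maximal subalgebra of $\so(4,1)$. So if $\langle A_1,A_2\rangle$ were not dense, then $A_1$ would normalise $SL_2\C$ and preserve the sphere $\C\cup\{\infty\}$. But $A_1(0)$ has $j$-component $-\beta \neq 0$.

Finally, let $\kappa_0=(1,0)$ and $\kappa_l = h_l\kappa_0$. We have $k\kappa_0=\kappa_0k$, and for $v=(\xi,\eta)$,
\[
R^{-1}J_R\, v \To (\eta,0) = \kappa_0\{\kappa_0,v\}.
\]
As the bracket is invariant, we obtain a spinor module. The centre of $\kappa_l$ is the only fixed point of $A_l$ in $\partial\hyp^4$. The fixed points of $A_1$ and $A_2$ are $\infty$ and $0$, and any two of the $A_l$ generate the same group, so the three fixed points are distinct. Thus for $n \neq l$, the centres of $\kappa_n$ and $A_n^{\pm1}\kappa_l$ differ from that of $\kappa_l$. Hence the simple lambda lengths are nonzero.
\end{proof}

\section{From seeds to closed surfaces}
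\label{Sec:plumbing}

Throughout this section we fix a seed in $L$, and a nondegenerate spinor module $V$ for it.

\subsection{Opening the cusps}

For $\eps \geq 0$ let
\[
T_\eps = \exp \begin{pmatrix} 0 & 1 \\ \eps^2 & 0 \end{pmatrix}.
\]
Then $T_0=T$. For $\eps>0$, the matrix $T_\eps$ has eigenvalues $e^{\pm\eps}$, and $J_{1/\eps}$ conjugates it to its inverse.

\begin{lem}
\label{Lem:open}
For small $\eps\geq0$ there are $g_l(\eps)\in L$, tending to $1$ as $\eps\to0$, such that the elements
\[
A_l(\eps) = g_l(\eps)\, m_l\,\iota_l(T_\eps)\, g_l(\eps)^{-1}
\]
satisfy $A_1(\eps)A_2(\eps)A_3(\eps)=1$ and generate a dense subgroup of $L$.
\end{lem}

\begin{proof}
We use a standard argument, as in \cite{Goldman84}. The derivative at $(1,1,1)$ of the map $(g_1,g_2,g_3)\mapsto\prod_l g_lA_lg_l^{-1}$ is
\[
(Y_1,Y_2,Y_3)\mapsto (1-\Ad A_1)Y_1+\Ad A_1\,(1-\Ad A_2)Y_2+\Ad(A_1A_2)(1-\Ad A_3)Y_3.
\]
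Suppose a vector is orthogonal to the image under the Killing form. The first term shows that it is fixed by $A_1$, and the second then shows that it is fixed by $A_2$. By density it is fixed by $L$, so it is zero. Thus the derivative is surjective, and the implicit function theorem provides the $g_l(\eps)$. Density persists by Lemma~\ref{Lem:dense}.
\end{proof}

For $\eps>0$ we also define
\[
W_l(\eps)=g_l(\eps)\,\iota_l(J_{1/\eps})\,g_l(\eps)^{-1}.
\]
This is an involution. Since $m_l^2=1$, it conjugates $A_l(\eps)$ to $A_l(\eps)^{-1}$.

The next lemma is the reason lambda lengths appear. It is essential that the convergence is uniform in $t$.

\begin{lem}
\label{Lem:rank_one}
For $t\in\Z$ let $R_t=\cosh(t\eps)/\eps$. As operators on $V$, and up to sign,
\[
R_t^{-w} A_l(\eps)^t\, W_l(\eps) = m_l^t\,\Pi_l+o(1)
\]
as $\eps\to0$, uniformly in $t$.
\end{lem}

\begin{proof}
With $s=\eps\tanh(t\eps)$, we compute
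\[
T_\eps^t J_{1/\eps}
=\begin{pmatrix} -\sinh t\eps & \eps^{-1}\cosh t\eps \\ -\eps\cosh t\eps & \sinh t\eps\end{pmatrix}
=\begin{pmatrix}1&0\\ s&1\end{pmatrix} J_{R_t} \begin{pmatrix}1&0\\ -s&1\end{pmatrix}.
\]
For every $t$ we have $|s|\leq\eps$ and $R_t\geq1/\eps$. Moreover $g_l(\eps)\to1$, and $m_l^t$ takes at most two values. The result now follows from \eqref{Eqn:limit}.
\end{proof}

\subsection{Gluing pants}
\label{Sec:gluing}

Take a cycle with $2g-2$ vertices, and colour its edges alternately $1$ and $2$. Parallel to each edge of colour $1$, add an edge of colour $3$. We obtain a connected trivalent graph in which each vertex meets one edge of each colour.

At each vertex place a copy of an oriented pair of pants. Give it a basepoint, joined to the three cuffs by an embedded tripod, so that the resulting boundary loops satisfy $a_1a_2a_3=1$. For each edge of colour $l$, glue the $l$th cuffs of the two adjacent pants, reversing boundary orientations and matching the ends of the tripods. We identify the resulting surface with $S$.

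Each edge of the graph gives a path $e$ between basepoints. The fundamental groupoid of $S$ on these basepoints is generated by the loops $a_l$ and the paths $e$. The relations are $a_1a_2a_3=1$ in each pair of pants, and $e\,a_l'\,e^{-1}=a_l^{-1}$ for each edge $e$ of colour $l$, where $a_l$ and $a_l'$ are the loops at its two ends. So the assignment
\[
a_l\mapsto A_l(\eps), \qquad e\mapsto W_l(\eps) \quad \text{for $e$ of colour $l$},
\]
is a representation of the groupoid. Restricting to one basepoint, we obtain
\[
\rho_\eps\colon\pi_1S\To L.
\]
Its image is dense, by Lemma~\ref{Lem:open}.

Let $\gamma$ be a simple closed curve which is not homotopic to a cuff, and put it in minimal position with the cuffs. They cut it into $N\geq1$ essential simple arcs. Up to sliding its endpoints, an essential simple arc in a pair of pants either joins two different cuffs along the tripod, or leaves a cuff, goes once around another, and returns. Hence $\gamma$ is freely homotopic to a loop
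\begin{equation}
\label{Eqn:word}
\prod_{r=1}^N a_{l_r}^{t_r}\, e_r\, s_r, \qquad t_r \in \Z.
\end{equation}
Here indices are taken modulo $N$, and $e_r$ is an oriented edge of colour $l_r$. If $l_{r+1}\neq l_r$ then $s_r=1$. If $l_{r+1}=l_r$ then $s_r=a_n^{\pm1}$ for some $n\neq l_r$. We have used the relations to move all the twisting at each crossing to one side of $e_r$.

We fix such an expression for each $\gamma$, and call the $t_r$ its \emph{twisting numbers}. Let $S_r$ be $1$ or $A_n^{\pm1}$, according as $s_r$ is $1$ or $a_n^{\pm1}$. The \emph{lambda length of the $r$th arc} is
\[
\lambda_r=\{\kappa_{l_r},S_r\kappa_{l_{r+1}}\}.
\]
It is one of the simple lambda lengths, so it is nonzero. From \eqref{Eqn:word} we also see that there is a constant $C$, independent of $\gamma$, with
\begin{equation}
\label{Eqn:upper}
|\gamma|\leq C\sum_{r=1}^N(1+|t_r|).
\end{equation}

\subsection{Products of lambda lengths}

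Let $\N_l(\theta)$ be the open cone of nonzero vectors in $V$ making an angle less than $\theta$ with $\kappa_l\F$.

\begin{prop}
\label{Prop:product}
For $\gamma$ as in \eqref{Eqn:word},
\[
\log\rad(\rho_\eps(\gamma))=\sum_{r=1}^N\big(w\log R_{t_r}+\log|\lambda_r|\big)+N\cdot o(1)
\]
as $\eps\to0$, uniformly in $\gamma$.
\end{prop}

\begin{proof}
Let $F_r \in L$ be the image of the $r$th factor of \eqref{Eqn:word}. By Lemma~\ref{Lem:rank_one}, up to sign,
\[
R_{t_r}^{-w}F_r=m_{l_r}^{t_r}\,\Pi_{l_r}S_r+o(1).
\]
Only finitely many operators $m_{l_r}^{t_r}\Pi_{l_r}S_r$ can occur. For $x \in \F$, the operator $\Pi_{l_r}S_r$ sends $\kappa_{l_{r+1}}x$ to $\kappa_{l_r}\lambda_rx$. Its whole image lies in $\kappa_{l_r}\F$, which $m_{l_r}$ preserves isometrically.

Let $\tau>0$. Since $\lambda_r\neq0$, we can choose first $\theta$ and then $\eps$ small enough that the following holds for every possible factor. If $v \neq 0$ lies in the closure of $\N_{l_{r+1}}(\theta)$, then
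\begin{equation}
\label{Eqn:cone}
F_rv\in\N_{l_r}(\theta/2)
\quad\text{and}\quad
\left|\,\log\frac{|F_rv|}{|v|}-\log\frac{R_{t_r}^w\,|\lambda_r|\,|\kappa_{l_r}|}{|\kappa_{l_{r+1}}|}\,\right|\leq\tau.
\end{equation}

The product $F_1\cdots F_N$ is conjugate to $\rho_\eps(\gamma)$. By \eqref{Eqn:cone} it maps $\N_{l_1}(\theta)$ into itself. The ratios $|\kappa_{l_r}|/|\kappa_{l_{r+1}}|$ cancel around the loop, so it multiplies norms on this cone by $\prod_r R_{t_r}^w|\lambda_r|$, up to a factor between $e^{-N\tau}$ and $e^{N\tau}$. The cone contains a real basis of $V$. Taking powers therefore gives the same bounds for the spectral radius.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:lengths}]
Apply Proposition~\ref{Prop:product} to the seed and spinor module of Proposition~\ref{Prop:seed4}, and use \eqref{Eqn:length_rad}.
\end{proof}

\subsection{Stability}

We now show that the lower bound survives a perturbation, even inside a larger group.

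\begin{prop}
\label{Prop:stable}
Suppose $\F=\R$, and that $L$ acts on $V$ through a homomorphism $L\To G$ and a linear representation of $G$. Then for each sufficiently small $\eps>0$, there are $c>0$ and a neighbourhood of $\rho_\eps$ in $\Hom(\pi_1S,G)$ on which \eqref{Eqn:displace} holds.
\end{prop}

\begin{proof}
Fix $\theta$ as in \eqref{Eqn:cone}, with $\tau=1$. Each factor has the form $A^tZ_0$, where $A=A_l(\eps)$ and $Z_0$ is the image of $e_rs_r$. There are finitely many such pairs $(A,Z_0)$. Write $l'$ for the colour of the next factor, and let $K$ be the set of unit vectors in the closure of $\N_{l'}(\theta)$. Since $R_t\geq e^{\eps|t|}/(2\eps)$, we can fix $\eps$ so small that
\begin{equation}
\label{Eqn:base}
A^tZ_0v\in\N_l(\theta/2) \quad\text{and}\quad |A^tZ_0v|\geq3e^{w\eps|t|}
\qquad (v\in K,\ t\in\Z).
\end{equation}
We claim that for all $(U,Z)$ close enough to $(A,Z_0)$,
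\begin{equation}
\label{Eqn:perturbed}
U^tZv\in\N_l(\theta) \quad\text{and}\quad |U^tZv|\geq e^{1+w\eps|t|/2}
\qquad (v\in K,\ t\in\Z).
\end{equation}

The limit in \eqref{Eqn:limit} has rank one, and $J_R=\diag(R,R^{-1})J_1$. So for $R>1$ the largest eigenvalue of $\iota_l(\diag(R,R^{-1}))$ is $R^w$, and it is simple. It follows that $A$ has a single eigenvalue of largest modulus, which is simple and has modulus $e^{w\eps}$. Thus for $U$ near $A$ and $t\geq0$,
\[
U^t=\chi_U^t\big(P_U+O(\vartheta^t)\big).
\]
Here the dominant eigenvalue $\chi_U$ and its rank one projection $P_U$ are continuous in $U$, while $\vartheta<1$ and the implied constant are uniform.

The growth in \eqref{Eqn:base} shows that $P_AZ_0$ does not vanish on $K$. The inclusion in \eqref{Eqn:base} then shows that the image of $P_A$ lies in the closure of $\N_l(\theta/2)$. As $K$ is compact, there is $t_0$ such that \eqref{Eqn:perturbed} holds for all $t\geq t_0$ and all $(U,Z)$ near $(A,Z_0)$. Since $A^{-1}$ is conjugate to $A$, the same argument applies for $t\leq-t_0$. The finitely many remaining values of $t$ follow from \eqref{Eqn:base} by continuity. This proves the claim.

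Now let $\rho$ be close to $\rho_\eps$. Extend $\rho$ to the groupoid by keeping the old values on the edges of a maximal tree. Then all the generators have images close to their old ones. Applying \eqref{Eqn:perturbed} to each factor of \eqref{Eqn:word} gives
\[
\log\rad(\rho(\gamma))\geq\sum_{r=1}^N\big(1+w\eps|t_r|/2\big).
\]
By \eqref{Eqn:upper}, this is at least a fixed positive multiple of $|\gamma|$. The same is true of the finitely many cuffs, whose spectral radii are close to $e^{w\eps}$.

Finally, the Cartan decomposition gives $\log\|h\|\leq C'd(x,hx)$ for all $h\in G$, for a suitable norm on $V$, basepoint $x$ and constant $C'$. Applying this to the powers of $h$ yields $\log\rad(h)\leq C'\ell(h)$, and \eqref{Eqn:displace} follows.
\end{proof}

\section{From dimension 4 to all simple groups}
\label{Sec:groups}

\subsection{Seeds in $SL_3\R$ and $SU(2,1)$}

Let $L$ be $SL_3\R$ or $SU(2,1)$, the latter defined by the Hermitian form $E_{13}-E_{22}+E_{31}$, where the $E_{ln}$ are elementary matrices. In both cases the matrices $E_{12}+E_{23}$ and $E_{21}+E_{32}$ generate the Lie algebra of the image of an irreducible homomorphism $\iota\colon PSL_2\R\To L$.

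A unipotent $U\in L$ is \emph{regular} if $(U-1)^2\neq0$. The regular unipotents form a single conjugacy class in $L$, which contains $\iota(T)$. Each fixes a unique full flag, consisting of the image and kernel of $(U-1)^2$. Two unipotents $U,U'$ are both regular, with transverse flags, exactly when
\begin{equation}
\label{Eqn:transverse}
\Tr\big((U-1)^2(U'-1)^2\big)\neq0.
\end{equation}

\begin{prop}
\label{Prop:seed3}
There is a seed in $L$ with every $m_l=1$ and every $\iota_l$ conjugate to $\iota$, such that for $n \neq l$ the flag of $A_l$ is transverse both to the flag of $A_n$ and to its own images under $A_n^{\pm1}$.
\end{prop}

\begin{proof}
For $s\in\C^\times$ let $x=s-1$ and $y=s^{-1}-1$, so that $x+y+xy=0$. Define
\[
A_1=\exp\big(2E_{12}+2E_{23}\big), \qquad
A_2=\exp\big(2xE_{21}+2yE_{32}\big), \qquad
A_3=(A_1A_2)^{-1}.
\]
These lie in $SL_3\R$ if $s$ is real, and in $SU(2,1)$ if $|s|=1$. Both $A_3$ and $A_3^{-1}$ have trace $3+4(x+y+xy)=3$, so $A_3$ is unipotent.

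Consider the traces \eqref{Eqn:transverse} for the pairs $(A_l,A_n)$ and $(A_l,A_n^{\pm1}A_lA_n^{\mp1})$. They are Laurent polynomials in $s$. At $s=-1$ we have $x=y$, and the $A_l$ are the images under $\iota$ of three parabolics with distinct fixed points. There, none of the traces vanishes. So they are all nonzero for all but finitely many $s$.

It remains to arrange density. Let $s\to1$, from above on the real line, or from the upper half plane along the unit circle. Conjugate by $\diag(a,1,a^{-1})\in L$, where $a=|x|^{1/2}$. Then $A_1$ and $A_2$ become $\exp(2aX)$ and $\exp(2a(Y+o(1)))$, where
\[
X=E_{12}+E_{23},\qquad Y=\zeta(E_{21}-E_{32}),
\]
and $\zeta$ is $1$ or $i$ respectively. We have $[X,Y]=\zeta\diag(1,-2,1)$. Taking its commutators with $X$ and $Y$, we find that the complex Lie algebra they generate contains $E_{12},E_{23},E_{21},E_{32}$. So $X$ and $Y$ generate the Lie algebra of $L$. Lemma~\ref{Lem:dense} now gives density when $s$ is close to $1$.
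\end{proof}

\subsection{A seed in $SO^0(3,2)$}

\begin{prop}
\label{Prop:seed32}
There is a seed in $SO^0(3,2)$ for which $\R^{3,2}$ is a nondegenerate spinor module.
\end{prop}

\begin{proof}
Take the inner product as bracket. Choose an orthogonal basis in which $v_1,v_2,v_3$ have square $1$ and $f_1,f_2$ have square $-1$. Identify $\so(3,2)$ with $\Lambda^2\R^{3,2}$.

Let $\mu_l$ be the identity on $V_l=\langle v_l,f_1,f_2\rangle$ and $-1$ on $V_l^\perp$. The $\mu_l$ lie in $SO^0(3,2)$, commute, and have product $1$. Define null vectors and nilpotent elements
\[
\xi_l=v_l+f_1,\qquad X_l=r_l\,\xi_l\wedge f_2\in\so(V_l),
\]
where $r_1=r_2=1$ and $r_3$ is a real variable. For $\delta \in \R$ and $Y_l\in\so(3,2)$, set
\[
A_l=\exp(\delta Y_l)\,\mu_l\exp(\delta X_l)\exp(-\delta Y_l).
\]
The function $\delta^{-1}\log(A_1A_2A_3)$ extends smoothly to $\delta=0$, where it equals
\[
\sum_{l=1}^3\Ad(\mu_1\cdots\mu_{l-1})\big((1-\Ad\mu_l)Y_l+X_l\big).
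\]

Decompose $\so(3,2)$ under the group generated by the $\mu_l$. The terms involving the $Y_l$ range over the sum of the nontrivial isotypic components. The trivial component is spanned by $f_1\wedge f_2$, whose coefficient above is $r_1+r_2+r_3$. So the displayed expression is a surjective affine function of $(Y_1,Y_2,Y_3,r_3)$, and $r_3=-2$ at its zeros. By the implicit function theorem, for small $\delta>0$ we can solve $A_1A_2A_3=1$ with the $Y_l$ bounded and $r_3\to-2$.

Choose an isomorphism $PSL_2\R\To SO^0(V_l)$ sending $T$ to $\exp(\delta X_l)$. Conjugating it and $\mu_l$ by $\exp(\delta Y_l)$ defines $\iota_l$ and $m_l$.

For $n\neq l$, the logarithms of $A_l^2$ and $A_nA_l^2A_n^{-1}$, divided by $2\delta r_l$, tend to $(v_l+f_1)\wedge f_2$ and $(-v_l+f_1)\wedge f_2$ respectively. These limits span $\R^{3,2}\wedge f_2$, which generates $\so(3,2)$. So for small $\delta$ we have a seed, by Lemma~\ref{Lem:dense}.

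Definition~\ref{Def:module} holds with $w=2$, and with $\kappa_l$ a suitable multiple of $\exp(\delta Y_l)\xi_l$. Up to these nonzero multiples, the simple lambda lengths tend to $\{\xi_l,\xi_n\}=-1$ and $\{\xi_l,\mu_n\xi_l\}=-2$. So they are nonzero for small $\delta$.
\end{proof}

\subsection{Spinor modules for larger groups}

Let $\g$ be the Lie algebra of $G$. We identify $G$ with the identity component of the real algebraic group $\operatorname{Aut}(\g)$.

\begin{lem}
\label{Lem:classification}
If $\g$ is not $\slin_2\R$ or $\slin_2\C$, then one of the following holds.
\begin{enumerate}
\item $\g$ contains $\slin_3\R$ or $\su(2,1)$.
\item $\g$ is $\so(5,\C)$, or $\so(d,1)$ with $d\geq4$.
\item $\g=\so(3,2)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Th\'eor\`eme 7.2]{BorelTits}, $\g$ contains a split subalgebra whose roots are the non-multipliable restricted roots of $\g$. This subalgebra contains $\slin_3\R$ if the real rank is at least $3$, or if the restricted root system has type $A_2$ or $G_2$.

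By the classification \cite[Appendix C]{Knapp}, the remaining algebras not covered by (2) or (3) are
\[
\su(d,1),\ \symp(d,1),\ \su(d,2),\ \symp(d,2)\ \ (d\geq2),\qquad
\so(d,2)\ \ (d\geq4),\qquad
\so^*(10),\ \mathfrak{e}_{6(-14)},\ \mathfrak{f}_{4(-20)}.
\]
The first four families clearly contain $\su(2,1)$. So do the rest, since $\so(4,2)\cong\su(2,2)$, $\so(6,2)\cong\so^*(8)\subset\so^*(10)$, $\so(8,2)\subset\mathfrak{e}_{6(-14)}$ and $\symp(2,1)\subset\mathfrak{f}_{4(-20)}$.
\end{proof}

In case (1), let $L$ be $SL_3\R$ or $SU(2,1)$. Its complexification is simply connected, so the inclusion of Lie algebras integrates to a homomorphism $L\To G$. In case (2), let $L=SO^0(4,1)$, with its standard map to $G$. In case (3), let $L=G=SO^0(3,2)$. We give $L$ the seed of Proposition~\ref{Prop:seed3}, \ref{Prop:seed4} or \ref{Prop:seed32} respectively.

\begin{lem}
\label{Lem:module}
In each case, some real representation of $G$ is a nondegenerate spinor module for the seed.
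\end{lem}

\begin{proof}
Case (3) is Proposition~\ref{Prop:seed32}. In the other cases, each pair $(\iota_l,m_l)$ is the conjugate of one standard pair $(\iota,m)$ by some $h_l\in L$.

Let $H=d\iota(\diag(1,-1))$, and let $\mathfrak{n}\subset\g$ be the sum of the eigenspaces of $\operatorname{ad}H$ with positive eigenvalue. Put $V=\Lambda^{\dim\mathfrak{n}}\g$, and let $\kappa_0$ span the top exterior power of $\mathfrak{n}$. The Killing form induces a $G$-invariant nondegenerate bilinear form $\{\cdot,\cdot\}$ on $V$.

The largest eigenvalue $w$ of $H$ on $V$ is simple, with eigenvector $\kappa_0$. The smallest is $-w$, and is also simple, with eigenvector $\iota(J_1)\kappa_0$. By invariance, the functional $\{\kappa_0,\cdot\}$ vanishes on every eigenspace except the lowest. It is therefore nonzero on the lowest. Hence, after rescaling the bracket,
\[
R^{-w}\iota(J_R)v\To\kappa_0\{\kappa_0,v\}.
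\]
As $m$ centralises $H$, it preserves $\R\kappa_0$. So the vectors $\kappa_l=h_l\kappa_0$ make $V$ a spinor module.

Let $P\subset L$ be the stabiliser of the flag, or ideal point, fixed by $\iota(T)$. It is generated by the centraliser of $H$ in $L$ and exponentials of elements of $\mathfrak{n}$. So it preserves $\mathfrak{n}$ and $\R\kappa_0$. Suppose $h\in L$ moves this flag to a transverse one, or this ideal point to a different one. Then $h\in P\,\iota(J_1)P$ by the Bruhat decomposition, and so $\{\kappa_0,h\kappa_0\}\neq0$. By Proposition~\ref{Prop:seed3} and the last paragraph of the proof of Proposition~\ref{Prop:seed4}, this applies to $h=h_l^{-1}h_n$ and $h=h_l^{-1}A_n^{\pm1}h_l$. Thus $V$ is nondegenerate.
\end{proof}

\subsection{Bending to dense representations}

The representation $\rho_\eps$ takes values in the image of $L$. We now move it out of this subgroup.

\begin{lem}
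\label{Lem:bend}
For small $\eps>0$, the representation $\rho_\eps$ is a limit of representations with dense image in $G$.
\end{lem}

\begin{proof}
In case (3) there is nothing to prove. In the other cases, let $A=A_2(\eps)$, and choose $h\in L$ with $A_3(\eps)=hAh^{-1}$. Let $\mathfrak{z}\subset\g$ be the subalgebra fixed by $\Ad A$. As $A$ is semisimple, $\mathfrak{z}$ is the Lie algebra of a reductive algebraic subgroup.

First we show that $\mathfrak{z}$ generates $\g$ as an $L$-module. By complete reducibility, it is enough to check that $A$ fixes a nonzero vector in each irreducible summand of $\g$. In case (1), $A$ is conjugate to $\iota(\diag(e^\eps,e^{-\eps}))$, and every nonzero representation of $PSL_2\R$ has a vector of weight zero. In case (2), each summand is the trivial, standard or adjoint representation of $SO^0(4,1)$, and a loxodromic element fixes a nonzero vector in each of these.

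Next we choose two elements which centralise $A$. A semisimple Lie algebra is generated by two elements \cite{Kuranishi}. Since generation is an open condition, they can be taken regular semisimple. Applying this to $[\mathfrak{z},\mathfrak{z}]$, we find that $\mathfrak{z}$ is generated by two Cartan subalgebras. Each of these is the Lie algebra of an algebraic torus. Outside countably many proper affine subspaces, the exponentials of its elements generate Zariski dense subgroups of that torus. So there are $z,z'\in\exp\mathfrak{z}$, arbitrarily close to $1$, such that the Zariski closure of $\langle z,z'\rangle$ has Lie algebra $\mathfrak{z}$.

Choose a maximal tree in the graph of Section~\ref{Sec:gluing} which omits an edge $e$ of colour $2$ and an edge $e'$ of colour $3$. Change the images of these two edges to
\[
zW_2(\eps) \quad\text{and}\quad hz'h^{-1}W_3(\eps).
\]
The groupoid relations still hold, so we obtain a representation $\rho$ close to $\rho_\eps$.

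The closure of the image of $\rho$ contains the image of $L$, by Lemma~\ref{Lem:open}. Considering the loops determined by $e$ and $e'$, we see that it also contains $z$ and $z'$. The Lie algebra of the Zariski closure is therefore an $L$-submodule containing $\mathfrak{z}$, and so equals $\g$. It follows that the Lie algebra of the ordinary closure is an ideal of $\g$. This ideal is nonzero and $\g$ is simple, so the image of $\rho$ is dense.
\end{proof}

\section{Mapping class group dynamics and energy}
\label{Sec:dynamics}

\subsection{Proper discontinuity}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
By Lemma~\ref{Lem:module} and Proposition~\ref{Prop:stable}, for small $\eps$ the inequality \eqref{Eqn:displace} holds on an open neighbourhood of $\rho_\eps$ in $\Hom(\pi_1S,G)$. Let $\U$ be the set of representations in this neighbourhood with dense image. It is nonempty by Lemma~\ref{Lem:bend}, and open by Lemma~\ref{Lem:dense}.

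Let $\Omega$ be the union of the $\Mod(S)$-translates of the image of $\U$ in $\Hom(\pi_1S,G)/G$. This is an open invariant set. Let $K\subset\Omega$ be compact, so that it is covered by finitely many of these translates. Each mapping class permutes the simple closed curves, and changes their lengths by a bounded factor. Hence \eqref{Eqn:displace} holds throughout $K$, with some constant $c_K>0$.

Fix a finite set $\Gamma$ of simple closed curves which fills $S$. Translation length is upper semicontinuous, so there is $C_K$ with $\ell(\rho(\gamma))\leq C_K$ for all $[\rho]\in K$ and $\gamma\in\Gamma$. Suppose $\varphi\in\Mod(S)$, and that both $[\rho]$ and $[\rho\circ\varphi]$ lie in $K$. Then
\[
c_K|\varphi(\gamma)|\leq\ell(\rho(\varphi(\gamma)))\leq C_K \qquad (\gamma\in\Gamma).
\]
This leaves finitely many possibilities for $\varphi(\Gamma)$. The stabiliser of a filling system is finite, so there are only finitely many such $\varphi$.
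\end{proof}

\subsection{Energy}

\begin{proof}[Proof of Theorem~\ref{Thm:energy}]
Let $f$ be a $\rho$-equivariant map, with energy $E(f)=\frac12\int_S|df|^2$. Consider an embedded annulus in $(S,J)$ with core curve $\gamma$, conformal to a cylinder of circumference $1$ and height $M$. Each horizontal circle lifts to an arc whose image under $f$ has length at least $\ell(\rho(\gamma))$. By the Cauchy--Schwarz inequality, $2E(f)\geq M\,\ell(\rho(\gamma))^2$. The supremum of $M$ over all such annuli is the reciprocal of the extremal length $\Ext_J(\gamma)$. So by \eqref{Eqn:displace},
\[
2E_\rho(J)\geq\frac{c^2|\gamma|^2}{\Ext_J(\gamma)}.
\]

Both $|\gamma|^2$ and $\Ext_{J_0}(\gamma)$ extend to continuous positive functions on nonzero measured foliations, homogeneous of degree $2$. The space of projective measured foliations is compact, so $\Ext_{J_0}(\gamma)\leq C|\gamma|^2$ for some constant $C$. The result now follows from Kerckhoff's formula \cite{Kerckhoff},
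\[
\sup_\gamma\frac{\Ext_{J_0}(\gamma)}{\Ext_J(\gamma)}=e^{2d_T(J_0,J)},
\]
in which the supremum is over simple closed curves.
\end{proof}

\section{Punctured torus groups}
\label{Sec:torus}

\subsection{A chain of tangent spheres}

Our example comes from a chain of spheres in $\$\R^3$ in which neighbours are tangent, but next-to-neighbours cross. Write a paravector as $z+hj$, with $z\in\C$ and \emph{height} $h\in\R$. For $1<\mu\leq1.1$, define
\[
a(z+hj)=\mu(-z+hj), \qquad \tau(z+hj)=z-hj.
\]
These two maps commute. Let $B$ be the closed ball with centre $o=1+6j$ and radius $r$, where
\[
r^2=1+36\left(\frac{\mu-1}{\mu+1}\right)^2.
\]
Note that $1<r<2$. Let $\sigma$ be the inversion in $\partial B$, and put $b=\sigma\tau$. Then $a$ and $b$ are orientation-preserving M\"obius transformations, so they lie in $PSL_2\$$. We take them as the images of the standard generators of the punctured torus group. For each $t\in\Z$,
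\begin{equation}
\label{Eqn:commutator}
[a^t,b]=(a^t\sigma a^{-t})\,\sigma
\end{equation}
is the product of the inversions in $a^t(\partial B)$ and $\partial B$.

\subsection{Simple curves and non-discreteness}

\begin{proof}[Proof of Theorem~\ref{Thm:torus}]
First, the choice of $r$ gives
\[
|a(o)-o|^2=(\mu+1)^2+36(\mu-1)^2=(\mu r+r)^2.
\]
So $a(\partial B)$ is tangent to $\partial B$. By \eqref{Eqn:commutator}, the commutator $[a,b]$ is conjugate to a product of reflections in distinct parallel planes. It is therefore a parabolic translation.

Second, the sphere $a^2(\partial B)$ has centre $\mu^2o$ and radius $\mu^2r$. For $\mu$ in our range,
\[
(\mu^2-1)r<(\mu^2-1)\sqrt{37}<(\mu^2+1)r.
\]
So this sphere crosses $\partial B$, at an angle $\theta\in(0,\pi)$ given by
\[
\cos\theta=1-\frac{(37-r^2)(\mu^2-1)^2}{2\mu^2r^2}.
\]
The angle is continuous in $\mu$ and tends to $0$ as $\mu\to1$. We can therefore fix $\mu$ so that $\theta/\pi$ is irrational. By \eqref{Eqn:commutator}, $[a^2,b]$ is then an elliptic element of infinite order, so the representation is not discrete.

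Finally we estimate lengths. Every $v\in B$ has height at least $4$. So for each $t\in\Z$, the point $\tau a^t(v)$ has height at most $-4\mu^t$, and its distance from $o$ is at least $4(1+\mu^t)$. In particular it lies outside $B$. Hence $ba^t$ maps $B$ into itself, with conformal derivative
\[
\frac{\mu^tr^2}{|\tau a^t(v)-o|^2}\leq\frac{\mu^t}{4(1+\mu^t)^2}\leq\frac14\,\mu^{-|t|}.
\]

The curve $a$ has translation length $\log\mu$. Any other non-peripheral simple closed curve, in minimal position, crosses $a$ at least once, and always in the same direction. So, up to conjugacy and inversion, it is represented by a word $ba^{t_1}\cdots ba^{t_N}$ with $N\geq1$. This word is a contraction of $B$, and its derivative at its fixed point is at most $4^{-N}\mu^{-(|t_1|+\cdots+|t_N|)}$. Its translation length is therefore at least
\[
N\log4+(|t_1|+\cdots+|t_N|)\log\mu,
\]
which is at least $\log\mu$ times its word length.
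\end{proof}

\end{document}
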